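# Three-body correction to the quantum linear Boltzmann equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the complete first density correction to the quantum linear Boltzmann equation from the Schrödinger equation for a tracer particle in an ideal Maxwell gas. It consists of a three-body term in the generator and two boundary maps determined by two-body scattering. For any fixed number of mean free times, the corrected equation reproduces the exact characteristic function of the tracer with an error $O(n^{3/2-\epsilon})$ in the gas density $n$, uniformly in the initial state. The mass ratio and the temperature are arbitrary. The potential is treated to all orders, provided its strength lies below a threshold that does not depend on the density. The uncorrected equation has an error of order $n$, and in general no semigroup does better.

## I. Introduction

A quantum particle moving through a dilute gas loses both coherence and energy in collisions. Building on a proposal by Diósi [1], Hornberger and Vacchini [2,3] described these effects by a single Lindblad equation containing the exact two-body scattering amplitudes, the *quantum linear Boltzmann equation* (QLBE). Their monitoring derivation postulates that collisions involving two gas particles, and repeated collisions with the same one, can be ignored. It provides no error estimate, and its treatment of momentum coherences has been debated [4].

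Rigorous low-density limits are known for a system with discrete levels [5] and for a particle among fixed scatterers [6]. There are also results for a particle weakly coupled to a boson field [7]. These works identify the leading kinetic equation. The next order in the density was obtained formally by Choh and Uhlenbeck for classical gases [8], and formal quantum versions have long been available [9]. Such expansions need justification, since recollisions make their higher coefficients diverge [9,10]. Recent error bounds for weak-coupling master equations [11,12] assume Gaussian baths and do not cover a gas at fixed interaction strength. We know of no earlier proof that resolves the next order for a freely moving quantum particle in a gas.

Here we obtain this order from the Hamiltonian dynamics, with no Markov assumption. The leading generator is exactly that of Ref. [2], including its energy shift. We show that the three-body term exists as a bounded operator, and that everything omitted is smaller than the correction.

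Several of the tools are standard: the grouping of a Dyson series into clusters overlapping in time [7], time-local cumulant expansions with an initial slip [13], and the use of free dispersion to sum the Born series for small pair potentials [14]. The transformation to Lindblad form is a low-density analogue of the memory dressing of Nathan and Rudner [11]. The main new ingredient is a determinant bound that controls the recollisions of one gas particle in the presence of arbitrarily many others.

Section II specifies the model, and Sect. III states the result. In Sect. IV the trace over the gas is reduced to Gaussian integrals, whose determinants are bounded in Sect. V. Section VI deduces the decay of the memory kernel, and Sect. VII the time-local equation. The connection with the QLBE is made in Sect. VIII. Limiting forms follow in Sect. IX and conclusions in Sect. X.

## II. A tracer particle in an ideal gas

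### A. Microscopic model

We set $\hbar$ and the gas particle mass $m$ to one. The tracer has mass $M=1/\kappa$, the reduced mass is $m_*=1/(1+\kappa)$, and in three dimensions

$$
\mathsf H=\frac{\kappa\mathsf P^2}{2}+\sum_a\Big[\frac{\mathsf p_a^2}{2}+V(\mathsf x_a-\mathsf X)\Big].
$$

The potential $V(x)=\int dQ\,\hat V(Q)e^{-iQ\cdot x}$ is a real Schwartz function. Its expansion in coherent states gives

$$
\hat V(Q)=(2\pi)^{-3/2}\int dc(x_0,\xi)\,e^{iQ\cdot x_0-|Q-\xi|^2/2}\tag{1}
$$

with a complex measure $c$ of finite total variation $\lambda$. We use $\lambda$ to measure the strength of $V$. For $V=V_0e^{-x^2/2}$ it equals $|V_0|$. The unit of length may be chosen freely.

Let $\mu(p)\propto e^{-\beta p^2/2}$ be the Maxwell distribution. Initially the gas is uncorrelated with the tracer. It contains a Poisson number of independent particles, with mean $nR^3$, each in the Gaussian state with Wigner function $R^{-3}e^{-\pi x^2/R^2}\mu(p)$. The limit $R\to\infty$ describes a uniform gas of density $n$ and defines the exact reduced evolution $\mathcal Z_t$.

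### B. Characteristic functions

We represent the tracer state $\rho$ by

$$
\chi(K,y)=\operatorname{Tr}\big(\rho\,e^{iK\cdot\mathsf X+iy\cdot\mathsf P}\big),\qquad \|\chi\|=\sup_{K,y}|\chi(K,y)|.
$$

Every state has $\|\chi\|=1$. This norm is weaker than the trace norm, but it controls interference fringes of every period in any quadrature. Superoperators act on bounded measurable functions $\chi$ and carry the induced norm. Their integrals are understood pointwise in $(K,y)$.

The free motion $(e^{t\mathcal L_0}\chi)(K,y)=\chi(K,y+\kappa tK)$ is an isometry. For bounded $\mathcal X$ we write $\mathcal X(t)=e^{-t\mathcal L_0}\mathcal Xe^{t\mathcal L_0}$ and define $e^{t(\mathcal L_0+\mathcal X)}$ by its Dyson series.

### C. The quantum linear Boltzmann equation

Let $f(p_f,p_i)=-4\pi^2m_*\langle p_f|V\Omega|p_i\rangle$, where $\Omega$ is the incoming Møller operator of the relative motion. For $|p_f|=|p_i|$ this is the scattering amplitude. With $p_i=m_*(p-\kappa P)$ and $q=m_*\kappa K/2$, put

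$$
\begin{aligned}
M(P,K;Q)=\frac1{m_*}\int dp\,&\mu(p)\,\delta\big(Q\cdot p_i-Q^2/2\big)\\
&\times f(p_i+q-Q,p_i+q)\,f^*(p_i-q-Q,p_i-q).
\end{aligned}\tag{2}
$$

The QLBE of Ref. [2] reads $\partial_t\rho=(\mathcal L_0+n\mathcal L)\rho$. The gain term of $\mathcal L$ transfers the element $\langle P-K/2|\rho|P+K/2\rangle$ from $P$ to $P+Q$ with the complex rate

$$
e^{-\beta\kappa^2K_\parallel^2/8}\,M(P,K_\perp;Q).\tag{3}
$$

Here $\parallel$ and $\perp$ refer to $Q$, and the exponential comes from the two square roots of $\mu$ in the jump operators. The loss term and the energy shift combine, by the optical theorem, to

$$
i\Pi(\mathsf P)\rho-i\rho\,\Pi(\mathsf P)^\dagger,\qquad \Pi(P)=\frac{2\pi}{m_*}\int dp\,\mu(p)f(p_i,p_i).\tag{4}
$$

## III. The corrected equation

All coefficients are determined by the two- and three-body problems. Let $\Phi^{[k]}_t$ be the reduced evolution in the interaction picture with exactly $k$ gas particles, and set

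$$
Z^{(1)}_t=\lim_{R\to\infty}R^3\big(\Phi_t^{[1]}-1\big),\qquad Z^{(2)}_t=\lim_{R\to\infty}\tfrac12R^6\big(\Phi_t^{[2]}-2\Phi_t^{[1]}+1\big).
$$

Put $G^{(1)}_t=\dot Z^{(1)}_t$ and $G^{(2)}_t=\dot Z^{(2)}_t-\dot Z^{(1)}_tZ^{(1)}_t$. The subtraction removes successive independent binary collisions, as in Ref. [8]. The collision operators and the initial slip are

$$
\mathcal G_j=\lim_{t\to\infty}e^{t\mathcal L_0}G^{(j)}_te^{-t\mathcal L_0},\qquad \mathcal J_t=Z^{(1)}_t-\int_0^t\mathcal G_1(r)\,dr.\tag{5}
$$

**Theorem.** *There is a numerical constant $\lambda_0>0$ such that the following holds for $\lambda\le\lambda_0$ and all $M,\beta>0$.*

*The limits $\mathcal G_1$, $\mathcal G_2$ and $\mathcal J=\lim_{t\to\infty}\mathcal J_t$ exist in norm. The operator $\mathcal L$ is bounded, and there is a bounded two-body operator $\mathcal A$ with*

$$
\mathcal G_1(t)-\mathcal L(t)=\frac{d}{dt}\mathcal A(t).\tag{6}
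$$

*Let $\mathcal K=\mathcal G_2+\mathcal G_1\mathcal A-\mathcal A\mathcal L$. For every $1<\alpha<3/2$ and $\tau>0$ there is a constant $C$ such that, for $0<n\le1/3$ and $0\le t\le\tau/n$,*

$$
\big\|\mathcal Z_t-e^{t(\mathcal L_0+n\mathcal G_1+n^2\mathcal G_2)}(1+n\mathcal J_t)\big\|\le Cn^\alpha,\tag{7}
$$

$$
\big\|\mathcal Z_t-(1+n\mathcal A)\,e^{t(\mathcal L_0+n\mathcal L+n^2\mathcal K)}\,(1+n\mathcal J_t-n\mathcal A)\big\|\le Cn^\alpha.\tag{8}
$$

Equation (8) is the corrected QLBE, with $\mathcal A$ given explicitly in Sect. VIII. The two outer factors account for collisions in progress at the final and initial times. On the kinetic time scale they contribute at order $n$, as does the term $n^2\mathcal K$.

Throughout the proof $\langle x\rangle=\max(1,|x|)$. The symbol $C_0$ denotes numerical constants, while $C$ may also depend on $V,M,\beta,\alpha,\tau$.

## IV. Evaluation of the environmental trace

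### A. Graphs and clusters

In the interaction picture the coupling to particle $a$ is

$$
\int dQ\,\hat V(Q)\,e^{iQ\cdot(\mathsf X+\kappa t\mathsf P-\mathsf x_a-t\mathsf p_a)}.
$$

A term of the Dyson series, called a *graph*, has $N$ vertices distributed over $k$ gas particles. Vertex $j$ has a time $t_j$, a particle label $a(j)$, and a *side* $\sigma_j=\pm$, according to whether it multiplies the density operator from the left or the right. Particle $a$ has $\nu_a$ vertices. Its *span* is the interval between the first and the last of them, and has length $T_a$.

Tracing over particle $a$ and including the Poisson weight gives the factor

$$
nR^3\exp\Big(-\frac{R^2}{4\pi}\Big|\sum_{j\in a}Q_j\Big|^2-\frac{w_a^2}{2\beta}\Big),\qquad w_a=\sum_{j\in a}t_jQ_j.
$$

The absolute contribution of a particle with $\nu$ vertices is therefore at most $n(2\pi)^3\|\hat V\|_\infty\|\hat V\|_1^{\nu-1}(2t)^\nu/\nu!$. At fixed $t$ the series converges uniformly in $R$, and the limit $R\to\infty$ can be taken term by term. Thus

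$$
Z_t:=e^{-t\mathcal L_0}\mathcal Z_t=\sum_{k\ge0}\frac{n^k}{k!}\int d\Gamma\;\Gamma ,
$$

where $\int d\Gamma$ sums over the vertex numbers and sides of $k$ labeled particles and integrates the ordered times of each particle over $[0,t]$. The Weyl relations yield

$$
\begin{aligned}
(\Gamma\chi)(K,y)=\int&\prod_j\big[-i\sigma_j\hat V(Q_j)\,dQ_j\big]\prod_a\Big[(2\pi)^3\delta\Big(\sum_{j\in a}Q_j\Big)e^{-w_a^2/2\beta}\Big]\\
&\times e^{-iB/2+iy\cdot Q-i\kappa K\cdot z}\;\chi\Big(K,y+\kappa\sum_aw_a\Big),
\end{aligned}\tag{9}
$$

with $Q=\frac12\sum_j\sigma_jQ_j$, $z=\frac12\sum_j\sigma_jt_jQ_j$, and

$$
B=-\sum_{t_j<t_l}\sigma_j\big(\kappa+\delta_{a(j)a(l)}\big)(t_l-t_j)\,Q_j\cdot Q_l .
$$

Let $u_{a\pm}(t)$ be the sum of $\sigma_jQ_j$ over the vertices of $a$ on side $\pm$ with $t_j<t$, and let $U_\pm=\sum_au_{a\pm}$. Using the delta functions in (9), we have

$$
B=\int dt\Big[\sum_a\big(u_{a+}^2-u_{a-}^2\big)+\kappa\big(U_+^2-U_-^2\big)\Big],\qquad w_a=-\int dt\,(u_{a+}-u_{a-}).\tag{10}
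$$

A particle with a single vertex drops out on summing over its side, so we take $\nu_a\ge2$. Shifting all times by $r$ turns $\Gamma$ into $\Gamma(r)$.

Call a graph a *cluster* if the union of its spans is connected. If the spans of one group of particles all precede those of another, (9) factorizes into the product of the two operators. Let $n^k\Sigma_k(t,s)\,dt\,ds$ be the sum of the $k$-particle clusters that begin at $s$ and end at $t$. Separating the last cluster gives the exact equation

$$
\dot Z_t=\sum_{k\ge1}n^k\int_0^t ds\,\Sigma_k(t,s)Z_s.\tag{11}
$$

### B. Gaussian integration

Insert (1) at every vertex. The integral (9) then has the weight $\exp(-\frac12\sum_j|Q_j-\xi_j|^2)$, the quadratic phase $-B/2$, and real linear phases.

For one Cartesian component, let $\mathcal N\subset\mathbb R^N$ be the Euclidean subspace on which $\sum_{j\in a}Q_j=0$ and $w_a=0$ for all $a$. Let $b_i$ be the eigenvalues of $B$ on $\mathcal N$, and put

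$$
D=\prod_i(1+b_i^2)^{1/2}.
$$

The function $\chi$ in (9) is constant along $\mathcal N$. Since

$$
\Big|\int dx\,e^{-(x-\xi)^2/2-ibx^2/2+i\eta x}\Big|\le\sqrt{2\pi}\,(1+b^2)^{-1/4}
$$

for all real $\xi,\eta$, the integral along $\mathcal N$ is at most $C_0^ND^{-3/2}$.

One direction remains for each particle, and we integrate it in absolute value. On the space $\sum_{j\in a}Q_j=0$ the functional $w_a$ has norm at least $T_a/\sqrt2$, so this integral is at most $C\langle T_a\rangle^{-3}$. Hence

$$
\|\Gamma\|\le C^k(C_0\lambda)^N\,D^{-3/2}\prod_a\langle T_a\rangle^{-3}.\tag{12}
$$

## V. Bounds on the determinant

The form $B$ is indefinite, and the recoil of the tracer couples all gas particles. We will bound $D$ from below by finding subspaces on which $B$ has a definite sign.

### A. Lines

The $+$ vertices of a particle cut its span into intervals, called its $+$ *lines*. The $-$ vertices cut the same span into $-$ lines. There are $\nu_a$ lines in total, and $\ell_e$ denotes the length of line $e$. We classify them as follows, breaking ties arbitrarily.

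- A line is *internal* if both its endpoints are vertices of its own side. At most two lines of a particle are not internal.
- On each side, all internal lines except the longest are *minor*. The *partner* of a minor line is that longest internal line.
- On each side, all non-minor lines except the longest are *offsets*. The partner of an offset is that longest non-minor line.

A particle has at most four non-minor lines, with at least one on each side. It therefore has at most two offsets. Define

$$
F=\prod_{e\text{ minor}}\langle\ell_e\rangle,\qquad d_a=\prod_{e\text{ offset of }a}\langle\ell_e\rangle .
$$

For a given particle $a$, let $m_1\ge m_2$ be the two largest values of $\langle\ell_e\rangle$ among the minor lines of the *other* particles, with missing values set to one. We claim that

$$
16^ND\ge F,\tag{13}
$$

$$
16^ND\ge\frac{F\,d_a}{CN^2\,m_1m_2},\tag{14}
$$

and, for any set $S$ of particles with pairwise disjoint spans,

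$$
16^ND\ge\prod_{a\in S}d_a.\tag{15}
$$

### B. Test vectors

The $r$-th exterior power of $B$ has norm at most $D$. By Hadamard's inequality, any vectors $v_1,\dots,v_r\in\mathcal N$ therefore satisfy

$$
|\det B(v_i,v_j)|\le D\prod_i|v_i|^2.\tag{16}
$$

Let $h_a(t)$ be constant on the $+$ lines of $a$, vanish outside the span, and have zero integral. Let $c_a(t)$ vanish on the span and be constant before and after it. Before the span, $c_a$ equals the adjacent value of $h_a$ if the first vertex has side $-$, and is zero otherwise. After the span the same rule is applied with the last vertex. Then

$$
u_{a+}=h_a+c_a-c_a(-\infty),\qquad u_{a-}=c_a-c_a(-\infty)
$$

jump only at vertices of the proper side and define a vector in $\mathcal N$. For a sum of such vectors, (10) becomes

$$
B=\sum_a\int h_a^2+\kappa\int\Big(\sum_ah_a\Big)^2+2\kappa\sum_{a\ne b}\int c_ah_b.\tag{17}
$$

Note that $c_a=0$ if $h_a$ is supported on internal lines, and that $\int c_ah_b=0$ if the two spans are disjoint. Exchanging the sides gives vectors for which $B$ is the negative of (17).

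To a minor or offset line $e$ with partner $e'$ we assign the test vector with

$$
h=1_e-(\ell_e/\ell_{e'})\,1_{e'}.
$$

Its squared norm is at most $8$. Choose a set $E$ of such lines, and suppose that

$$
\pm B\ge\frac12\sum_a\int h_a^2\tag{18}
$$

on the span of the chosen vectors of side $\pm$. The right-hand side is at least $\frac12\sum_{e\in E}\ell_eh(e)^2$, and the map from the coefficients of the test vectors to the values $h(e)$ is triangular with unit diagonal. The matrix of $B$ thus has diagonal blocks $B_+$ and $-B_-$, where $B_\pm>0$ and $\det B_+\det B_-\ge\prod_{e\in E}(\ell_e/2)$. With $X$ its off-diagonal block, the modulus of its determinant is

$$
\det B_+\,\det\big(B_-+X^TB_+^{-1}X\big)\ge\det B_+\det B_- .
$$

By (16), condition (18) therefore implies

$$
16^ND\ge\prod_{e\in E}\ell_e.\tag{19}
$$

For (13), let $E$ consist of the minor lines of length at least one. For (15), take the offsets of length at least one of the particles in $S$. In both cases the last term of (17) vanishes, so (18) holds.

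### C. Offsets in the presence of other particles

To prove (14), let $E$ contain some minor lines together with some offsets of $a$. Let $\Lambda_0$ be the total length of the chosen lines of the other particles. We show that (18) holds if every chosen offset has length at least $\Lambda\ge16\kappa^2\Lambda_0$.

Only $c_a$ can be nonzero. Its values are values of $h_a$ on a chosen offset or its partner, so $\sup c_a^2\le\Lambda^{-1}\int h_a^2$. The Cauchy–Schwarz inequality gives

$$
\sum_{b\ne a}\int|h_b|\le2\Lambda_0^{1/2}\Big(\sum_{b\ne a}\int h_b^2\Big)^{1/2}.
$$

The last term of (17) is then at most $2\kappa(\Lambda_0/\Lambda)^{1/2}\sum_b\int h_b^2$ in modulus, which proves (18).

Write $d_a=\delta_1\delta_2$ for the factors of the two offsets, with $\delta_1\ge\delta_2\ge1$, and put $\Lambda_i=1+16\kappa^2Nm_i$.

If $\delta_2\ge\Lambda_2$, choose both offsets and all minor lines of length at least one, except the line corresponding to $m_1$. Equation (19) gives $16^ND\ge Fd_a/m_1$.

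If $\delta_2<\Lambda_2$, choose all minor lines of length at least one, and add the longer offset when $\delta_1\ge\Lambda_1$. This gives $16^ND\ge F\delta_1/\Lambda_1\ge Fd_a/(\Lambda_1\Lambda_2)$. Both cases imply (14).

## VI. Decay of the memory kernel

Summing (12) over clusters gives bounds $\|\Sigma_k(t,s)\|\le g_k(t-s)$. We now show that

$$
\int_0^\infty dL\,\big[g_1(L)\langle L\rangle^\alpha+g_2(L)\langle L\rangle^{\alpha-1}\big]\le C,\qquad \sum_{k\ge3}n^k\int_0^{\tau/n}dL\,g_k(L)\le Cn^{1+\alpha}.\tag{20}
$$

### A. Decay in the longest span

Let $a$ be a particle with the longest span $T$ in the cluster, and put $\vartheta_b=\langle T_b\rangle^2/d_b\ge1$ for every particle $b$. Let $l_1\ge l_2\ge l_3$ be the three largest values of $\langle\ell_e\rangle$ among all minor lines, again padded with ones. Then

$$
D^{-5/4}\le C\,C_0^N\,F^{-5/4}\,\langle T\rangle^{-3/2}\,(l_1l_2l_3)^{1/2}\prod_b\vartheta_b^{3/4}.\tag{21}
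$$

To see this, suppose first that $l_1$ belongs to a particle $b\ne a$, so that $\langle T_b\rangle\ge l_1$. Use (14) for $a$ with exponent $3/4$ and for $b$ with exponent $1/2$. Apart from $CC_0^NF^{-5/4}$, this gives

$$
\Big(\frac{l_1l_2\vartheta_a}{\langle T\rangle^2}\Big)^{3/4}\Big(\frac{l_2l_3\vartheta_b}{l_1^2}\Big)^{1/2},
$$

and $l_1^{-1/4}l_2^{5/4}\le(l_1l_2)^{1/2}$. Otherwise use (14) for $a$ with exponent $3/4$ and (13) with exponent $1/2$, noting that $(l_2l_3)^{3/4}\le(l_1l_2l_3)^{1/2}$.

Now fix $0<\delta<1$ with $\alpha'=\frac32(1-\delta)>\alpha$. Let $S$ and $S'$ be disjoint, possibly empty, sets of particles, each with pairwise disjoint spans. Write

$$
D^{-3/2}=\big(D^{-5/4}\big)^{1-\delta}\,D^{-\delta/8}\,D^{-\delta/8}\,D^{-1/4-\delta},
$$

and bound the four factors by (21), by (15) for $S$, by (15) for $S'$, and by (13). Equation (12) becomes

$$
\|\Gamma\|\le\langle T\rangle^{-\alpha'}\prod_b\omega_b\prod_{b\in S\cup S'}\langle T_b\rangle^{-\delta/4},\tag{22}
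$$

with the single-particle weights

$$
\omega_b=C(C_0\lambda)^{\nu_b}\langle T_b\rangle^{-3}\vartheta_b^{7/8}\prod_{e\text{ minor of }b}\langle\ell_e\rangle^{-\gamma_e}.
$$

Here $\gamma_e=1+\delta/4$ for the three longest minor lines of $b$, and $\gamma_e=5/4$ for its other minor lines.

Fix the starting time of $b$ and sum over all its remaining data. For every $H\ge1$,

$$
\int_{H\le\langle T_b\rangle<2H}\omega_b\le C.\tag{23}
$$

Indeed, we may use as coordinates $T_b$ and the lengths of the minor and offset lines, with unit Jacobian. The number of ways to choose the sides of the two end vertices, the number of lines on each side, and the roles of the lines is polynomial in $\nu_b$. The integral of $\vartheta_b^{7/8}$ over the offsets is at most $CH^2$, and that of $\langle T_b\rangle^{-3}$ over $T_b$ is at most $CH^{-2}$. Each minor line gives a factor $5$, except for at most three that give $1+4/\delta$. The sum over $\nu_b$ therefore converges for $\lambda\le\lambda_0$, with $\lambda_0$ independent of all other parameters.

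### B. Summation over clusters

By time translation we may let the longest particle start at time zero. We sum over dyadic ranges $H\le\langle T\rangle<2H$.

For $k=1$, the moment in (20) is at most $C\sum_HH^{\alpha-\alpha'}<\infty$. For $k=2$, the second particle starts in $[-T,T]$ and has span at most $T$. By (23) it contributes at most $CH\log(2H)$. Since $L\le2T$, this moment is finite as well.

For $k\ge3$, connectedness provides two further particles starting in $[-2T,2T]$. Including their density factors, they contribute at most $C[nH\log(1/n)]^2$. Selecting the three labels turns $1/k!$ into $1/(k-3)!$. For the remaining particles we keep only the conditions that they start in $[-\tau/n,\tau/n]$ and have span at most $\tau/n$. We split them at the length $L_0=1/[n\log(1/n)]$.

The spans exceeding $L_0$ cover at most $C+C\log\log(1/n)$ dyadic ranges. By (23), the sum over any number of such particles is at most $C[\log(1/n)]^C$.

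For the shorter ones, divide the time axis into slots of length $L_0$. Among the particles starting in each occupied slot, select the one with the lowest label. Those selected in even slots have disjoint spans and form $S$, and those in odd slots form $S'$. The total weight of one particle starting in a given slot is

$$
W\le CnL_0\log(1/n)\le C.
$$

For the selected particle the extra factor in (22) makes the dyadic sum converge, so its weight is $W'\le CnL_0$. Each slot thus contributes at most $1+W'e^W\le1+CnL_0$. There are at most $2+2\tau/(nL_0)$ slots, so their product is bounded.

Altogether, the clusters with $k\ge3$ contribute at most

$$
Cn^3[\log(1/n)]^C\sum_{H\le\langle\tau/n\rangle}H^{2-\alpha'}\le Cn^{1+\alpha},
$$

which completes the proof of (20).

## VII. The time-local equation

Let $t\le\tau/n$. Equations (11) and (20) and Gronwall's inequality give $\|Z_t\|\le C$ and $\|\dot Z_t\|\le Cn$. Comparing powers of $n$ in (11) shows that

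$$
G^{(1)}_t=\int_0^tds\,\Sigma_1(t,s),\qquad G^{(2)}_t=\int_0^tds\Big[\Sigma_2(t,s)-\Sigma_1(t,s)\int_s^tdr\,G^{(1)}_r\Big].\tag{24}
$$

For $s\le r\le t$ and $L=t-s$, the difference $\dot Z_r-nG^{(1)}_rZ_t$ is $O(n^2\langle L\rangle)$ by (11) and (20). It is also $O(n)$, and hence $O(n^\alpha\langle L\rangle^{\alpha-1})$. Integration gives

$$
Z_s=\Big(1-n\int_s^tG^{(1)}_r\,dr\Big)Z_t+O\big(n^\alpha\langle L\rangle^\alpha\big).
$$

Insert this in the term $k=1$ of (11), and insert $Z_s=Z_t+O((nL)^{\alpha-1})$ in the term $k=2$. By (20),

$$
\dot Z_t=\big(nG^{(1)}_t+n^2G^{(2)}_t\big)Z_t+O(n^{1+\alpha}).\tag{25}
$$

Next extend the $s$-integrals in (24) to $-\infty$, also inside $G^{(1)}_r$. They converge by (20). By covariance under time shifts, the results have the form $\mathcal G_1(t)$ and $\mathcal G_2(t)$. Moreover,

$$
\|G^{(1)}_t-\mathcal G_1(t)\|\le C\langle t\rangle^{-\alpha},\qquad \|G^{(2)}_t-\mathcal G_2(t)\|\le C\langle t\rangle^{1-\alpha}.\tag{26}
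$$

The contributions from $s<0$ are bounded directly by the moments in (20). The only other term is bounded by $C\int_0^tds\,g_1(t-s)\int_s^t\langle r\rangle^{-\alpha}dr$, which is $O(\langle t\rangle^{-\alpha})$ on splitting at $s=t/2$. The limits (5) therefore exist, and $\|\mathcal J_t-\mathcal J\|\le C\langle t\rangle^{1-\alpha}$.

Let $Y_{t,r}$ be the propagator generated by $n\mathcal G_1(t)+n^2\mathcal G_2(t)$. Since $n^2\int_0^{\tau/n}\langle r\rangle^{1-\alpha}dr\le Cn^\alpha$, Duhamel's formula with (25) and (26) yields

$$
Z_t=Y_{t,0}+n\int_0^tdr\,Y_{t,r}\big[G^{(1)}_r-\mathcal G_1(r)\big]Z_r+O(n^\alpha).
$$

In the integral, $Y_{t,r}=Y_{t,0}+O(nr)$ and $Z_r=1+O(nr)$. By (26) these remainders again contribute $O(n^\alpha)$. Hence $Z_t=Y_{t,0}(1+n\mathcal J_t)+O(n^\alpha)$, which is (7).

## VIII. Relation to the Lindblad generator

### A. The time assigned to a collision

The operator $\mathcal G_1$ is the sum of all one-particle graphs whose last vertex lies at time zero. Graphs with vertices on one side only have $Q=0$ and are invariant under time shifts.

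For a two-sided graph, let $t_\pm$ be the last vertex time on side $\pm$. Shift the graph by $r=|t_+-t_-|/2$, so that $t_\pm=\pm s/2$ with $s\in\mathbb R$. Call the resulting sum of all graphs $\mathcal G'$. Then

$$
\mathcal G_1(t)-\mathcal G'(t)=\frac{d}{dt}\mathcal A'(t),\qquad \mathcal A'=-\int d\Gamma\int_0^rdr'\,\Gamma(r'),\tag{27}
$$

where the sum runs over the two-sided graphs of $\mathcal G_1$. Since $r$ is at most the span, $\mathcal A'$ is bounded by (20).

To identify $\mathcal G'$, write $e^{-w^2/2\beta}$ as an average over the gas momentum $p$ and fix the tracer momenta $P\mp K/2$. The $+$ vertices then form the Dyson series of $-iV\Omega$ in the relative motion. At fixed initial and final momenta, each term is a Gaussian integral with a diagonal phase in the momenta of the internal lines. The argument of Sect. IV B, with (16) applied to the vectors $1_e$, bounds it by $(C_0\lambda)^\nu\prod_e\langle\ell_e\rangle^{-3/2}$. The series therefore converges absolutely and uniformly. Its sum is

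$$
\frac{i\,f(p_i+q-Q,p_i+q)}{4\pi^2m_*}\exp\Big(-\frac{it_+}{m_*}\big[Q\cdot(p_i+q)-Q^2/2\big]\Big).
$$

The $-$ side gives the complex conjugate, with $q\to-q$ and $t_+\to t_-$. The $s$-integral yields $2\pi m_*\delta(Q\cdot p_i-Q^2/2)$. Including the factor $(2\pi)^3$ from (9), the gain rate of $\mathcal G'$ is exactly $M(P,K;Q)$ of Eq. (2). The one-sided graphs sum to (4).

### B. The component parallel to the momentum transfer

In (9), the integrand multiplying $\chi$ depends on $K$ only through $e^{-i\kappa K\cdot z}$. By (3), $\mathcal L$ is obtained from $\mathcal G'$ on replacing this factor by $e^{-i\kappa K_\perp\cdot z-\beta\kappa^2K_\parallel^2/8}$ in the two-sided graphs.

A time shift by $t$ multiplies either integrand by $e^{-i\kappa tK\cdot Q}$. We therefore define $\mathcal A''$ by the same two-sided graphs, with the factor replaced by

$$
\begin{aligned}
&\frac{e^{-i\kappa K\cdot z}-e^{-i\kappa K_\perp\cdot z-\beta\kappa^2K_\parallel^2/8}}{-i\kappa K\cdot Q}\\
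&\qquad=\frac{e^{-i\kappa K_\perp\cdot z}}{|Q|}\Big[z_\parallel\int_0^1d\theta\,e^{-i\theta\kappa K_\parallel z_\parallel}+i\,\frac{1-e^{-\beta\kappa^2K_\parallel^2/8}}{\kappa K_\parallel}\Big].
\end{aligned}\tag{28}
$$

Then (6) holds with $\mathcal A=\mathcal A'+\mathcal A''$, provided the series for $\mathcal L$ and $\mathcal A''$ converge in norm. We now verify this.

Fix $Q$ and the lengths of the internal lines, to which $e$ refers in this subsection. Let $\sigma_e$ be the side of $e$ and $u_e$ the value of $u_{\sigma_e}$ on it. Put $\ell_*=\max_e\ell_e$ and $\Delta=\sum_e\sigma_e\ell_e$, both zero if there are no internal lines. Equation (10) gives

$$
B=(1+\kappa)\Big[\sum_e\sigma_e\ell_e\,u_e\cdot(u_e-Q)-Q\cdot w\Big],\qquad w_\perp=-\sum_e\sigma_e\ell_eu_{e\perp}.
$$

Since $t_++t_-=0$, the vector $z=\frac12\sum_j\sigma_j(t_j-t_{\sigma_j})Q_j$ does not depend on $s$. Change variables from $s$ to $w_\parallel$. The Jacobian is $1/|Q|$, and the Gaussian in $w_\parallel$ is integrable.

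At fixed $w_\parallel$ the parallel components of the $u_e$ are unconstrained. By (16) with the vectors $1_e$, they contribute $C_0^\nu\prod_e\langle\ell_e\rangle^{-1/2}$. The two perpendicular components contribute $CC_0^\nu\langle\ell_*\rangle^{-2}D_\perp^{-1}$, as in Sect. IV B, where $D_\perp$ is the determinant on the subspace $\sum_e\sigma_e\ell_eu_e=0$. It satisfies

$$
D_\perp\ge C_0^{-\nu}\,\langle\Delta\rangle\,\langle\ell_*\rangle^{-2}\prod_e\langle\ell_e\rangle.\tag{29}
$$

For $|\Delta|<2\nu$ this follows from the minor-line vectors used for (13). For $|\Delta|\ge2\nu$, use the vectors $1_e-\sigma_e\sigma_*(\ell_e/\ell_*)1_*$, where $*$ is the longest line and $e$ runs over the other lines with $\ell_e\ge1$. Their matrix is diagonal plus rank one. Up to powers of $1+\kappa$, its determinant has modulus $|\Delta'|\ell_*^{-2}\prod_e\langle\ell_e\rangle$, where $\Delta'$ omits from $\Delta$ the lines shorter than one. Since $|\Delta'|\ge|\Delta|/2$, Eq. (29) follows from (16).

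The factor (28) costs at most a further $C\nu^2\langle\ell_*\rangle/|Q|$. Indeed, its last fraction is bounded, and $|t_j-t_{\sigma_j}|\le\nu\ell_*$. A factor $Q_j$ from $z_\parallel$ can be absorbed in $\hat V(Q_j)$, which remains a Schwartz function and has a representation (1).

Fixing $Q$ leaves a shifted Gaussian in $Q$ of variance at most $\nu$. Its integral against $|Q|^{-1}+|Q|^{-2}$ is at most $C\nu$. Both series are thus bounded by

$$
C\sum_\nu(C_0\lambda)^\nu\int\prod_e\frac{d\ell_e}{\langle\ell_e\rangle^{3/2}}\;\frac{\langle\ell_*\rangle}{\langle\Delta\rangle}.
$$

Integrate the longest line first. By Hölder's inequality, $\int d\ell\,\langle\ell\rangle^{-1/2}\langle\ell-x\rangle^{-1}$ is bounded uniformly in $x$. Each other line gives a factor $3$, so the sum converges for $\lambda\le\lambda_0$. This proves (6).

### C. Transformation of the equation

Let $Y'_t$ be the propagator from time zero generated by $n\mathcal L(t)+n^2\mathcal K(t)$, and put

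$$
\tilde Y_t=[1+n\mathcal A(t)]\,Y'_t\,(1-n\mathcal A).
$$

By (6) and the definition of $\mathcal K$,

$$
\frac{d}{dt}\tilde Y_t=\big[n\mathcal G_1(t)+n^2\mathcal G_2(t)\big]\tilde Y_t+O(n^3),\qquad \tilde Y_0=1+O(n^2).
$$

Hence $Y_{t,0}=\tilde Y_t+O(n^2)$ for $t\le\tau/n$. Inserting this in (7) gives (8) and completes the proof of the theorem.

## IX. Limiting forms

### A. Accuracy of the uncorrected equation

Dropping the corrections in (8) gives

$$
\big\|\mathcal Z_t-e^{t(\mathcal L_0+n\mathcal L)}\big\|\le Cn\qquad(t\le\tau/n).\tag{30}
$$

This order cannot be improved in general. At $K=0$ the free motion acts trivially, and (6) gives $\mathcal G_1=\mathcal L$. For fixed $\tau>0$, Eq. (7) then reads

$$
\mathcal Z_{\tau/n}=e^{\tau\mathcal L}+n\Big[e^{\tau\mathcal L}\mathcal J+\int_0^\tau dr\,e^{(\tau-r)\mathcal L}\mathcal G_2e^{r\mathcal L}\Big]+O(n^\alpha).\tag{31}
$$

The slip at $K=0$ is $\mathcal J=-\int_0^\infty dL\,L\,\Sigma_1(L,0)$. By (9), its two-vertex part maps $\chi$ to $\int dw\,j(y,w)\chi(0,y+\kappa w)$, with

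$$
j(y,w)=4(2\pi)^3e^{-w^2/2\beta}\int_0^\infty dx\,|\hat V(xw)|^2\sin\frac{x\,w\cdot y}{2}\,\sin\frac{x[w\cdot y+(1+\kappa)w^2]}{2}.
$$

This kernel is integrable in $w$ and continuous for $w\ne0$. If $V\neq0$, choose $w_0\ne0$ with $\hat V(w_0)\ne0$ and set $y=-(1+\kappa)w_0/2$. The two sines are then opposite, so $j(y,w_0)<0$. By uniqueness of the Fourier transform, the two-vertex part does not annihilate all Gaussian packets $\chi(0,y)=e^{iP_0\cdot y-y^2}$.

For the potential $\zeta V$, the operator $\mathcal J$ is analytic in $\zeta\in(-1,1)$, and we have just shown that its $\zeta^2$ coefficient is nonzero. Thus $\mathcal J\ne0$ except at isolated couplings, and in that case two consequences follow.

First, the bracket in (31) is entire in $\tau$ and equals $\mathcal J$ at $\tau=0$. The error of the QLBE is therefore exactly of order $n$, except possibly at isolated kinetic times.

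Second, (31) gives at $K=0$

$$
\mathcal Z_{2\tau/n}-\mathcal Z_{\tau/n}^2=-n\,e^{\tau\mathcal L}\mathcal Je^{\tau\mathcal L}+O(n^\alpha).
$$

The leading term is nonzero because $e^{\tau\mathcal L}$ is invertible. Hence no semigroup, however its generator depends on $n$, approximates $\mathcal Z_t$ with a norm error $o(n)$ on a kinetic time interval. The boundary factors in (8) cannot both be dispensed with.

### B. Classical equation with triple collisions

For the momentum distribution $\varphi_t(P)=\langle P|\rho_t|P\rangle$ the estimate also holds in total variation. Let $\varphi_0$ be a Schwartz function, and use at $K=0$ the norm

$$
\max_{|\gamma|\le2}\ \sup_y\ \langle y\rangle^2\,|\partial_y^\gamma\chi(0,y)|.
$$

Each derivative of (9) either acts on $\chi$ or produces a sum of factors $Q_j$, which are absorbed in $\hat V(Q_j)$. The weight costs at most $C\prod_a(1+\kappa|w_a|)^2$, which is absorbed by the Gaussians in $w_a$. Thus (12) changes only by a factor $C^kN^2$, and Sects. VI and VII apply as before, after decreasing $\lambda_0$ by a numerical factor.

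This norm dominates the Sobolev norm $H^2$ in $y$, and hence the $L^1$ norm in $P$. Therefore, for $t\le\tau/n$,

$$
\big\|\varphi_t-e^{t(n\mathcal L+n^2\mathcal G_2)}(1+n\mathcal J_t)\varphi_0\big\|_{L^1}\le C(\varphi_0)\,n^\alpha .
$$

Here $\mathcal L$ acts as the classical linear Boltzmann operator with cross section $|f|^2$, and $\mathcal G_2$ is its quantum Choh–Uhlenbeck correction.

## X. Conclusions

For potentials below a fixed strength, the QLBE is the leading term of a controlled density expansion of the Hamiltonian dynamics, and Eq. (8) supplies the full next order. The derivation also bears on the debate about the off-diagonal gain term [4]. The binary rate (2) is linear in the gas distribution. The projection of $K$ and the square roots of $\mu$, which produce the Lindblad form, amount to the bounded change of variables $1+n\mathcal A''$.

The result has limitations. The condition $\lambda\le\lambda_0$ excludes bound states and hard cores. Coherences are controlled through the characteristic function rather than in trace norm. We have not shown that $\mathcal L+n\mathcal K$ has Lindblad form, so the corrected evolution is only known to lie within $O(n^\alpha)$ of a completely positive map. Finally, formal kinetic theory [9,10] suggests that the true remainder is of order $n^2\log(1/n)$, which our bound does not reach.
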